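# Adding modular quantifiers makes quantifier rank uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study first-order logic with modular counting quantifiers on finite words, under a bound on the quantifier rank. Definability of a regular language at rank $k$ is decidable for $k\le 2$ and undecidable for every $k\ge 3$. Separation is decidable for $k\le 1$ and undecidable for every $k\ge 2$. Thus the least rank of a sentence defining a given language cannot be computed, even for star-free languages, and no algorithm finds the moduli that such a sentence needs. The negative results hold with or without regular numerical predicates. On the algebraic side, separation by finite metabelian groups is undecidable, and the metabelian kernel of a finite monoid is not computable.

The proofs rest on an encoding of counter machines by flows on a torus, and on a transformation of languages that raises the rank by exactly one.

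## 1 Introduction

Since Büchi (1960) identified the regular languages with those definable in monadic second-order logic, each fragment of that logic has come with a *definability problem*: given a regular language, decide whether the fragment defines it. The solution for first-order logic, by Schützenberger (1965) and McNaughton and Papert (1971), has served as a model for many others. A second test, *separation*, asks whether some language of the fragment contains one given regular language and avoids another.

First-order logic cannot count modulo an integer, and there are two classical ways to give it this ability. The first is to add *modular predicates*, which test the residue of a position (Barrington et al., 1992). Dartois and Paperman (2014) gave a general treatment of this enrichment. They isolated its main difficulty as the *delay question*: can one compute, from a language, a modulus that suffices whenever some modulus does? They answered it positively for several families of fragments. Place, Ramanathan and Weil (2019) did the same for separation, in the presence of the successor.

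The second way is to add *modular quantifiers*, which test the residue of the number of positions satisfying a formula. For the resulting logic $\mathrm{FO{+}MOD}$, definability is decidable by Straubing, Thérien and Thomas (1995), and separation is decidable by van Gool and Steinberg (2019).

This article is about the most basic resource of that logic, the quantifier rank. For a fixed modulus there are only finitely many languages of rank $k$ over an alphabet, and both problems are decidable. Everything therefore depends on the delay question. We settle it at every rank. From rank 3 on the answer is negative, and definability is undecidable. For instance, no algorithm decides whether a first-order sentence of rank 4 is equivalent to an $\mathrm{FO{+}MOD}$ sentence of rank 3.

Classes of regular languages with undecidable definability or separation have been known for a long time. See Albert, Baldinger and Rhodes (1992), Rhodes and Steinberg (1999), Auinger and Steinberg (2003) and Auinger (2010). Those classes were constructed for the purpose, and the undecidable problem is encoded in their definition. The fragments considered here are standard ones.

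Our starting point is a result on groups. Separation is decidable for the class of all finite groups (Ash, 1991) and for the finite abelian groups (Delgado, 1998); see also Place and Zeitoun (2023). For finite metabelian groups, Marion, Silva and Tracey (2023) decide membership in the closure of a finitely generated subgroup of a free group. We show that separation by these groups is nevertheless undecidable. The closest earlier result is due to Lohrey and Steinberg (2011), who proved that rational subset membership is undecidable in free metabelian groups. They use flows, as we do, but their problem concerns exact membership, whereas ours concerns all finite quotients.

**Proof methods.** A sentence of rank 2 can read a word as a path in a finite torus and count how often each edge is used. We encode a counter machine by affine rules on the integers, following Conway (1972), so that a computation becomes a staircase path whose corners lie on prescribed lines. A regular language cannot check where the corners are. It can, however, continue with one walk along each line, and ask that these walks cancel the marks left at the corners. Finite quotients are handled by recursive inseparability, as in Gurevich (1966). This treats separation at rank 2. To reach definability at rank 3, we write the run of an automaton into the word in a way that rank 2 cannot see. A padding argument then carries both results to all higher ranks.

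**Organization of the paper.** Section 2 fixes notation. Section 3 treats a fixed modulus and proves the transfer theorem between ranks. The main results are stated in Section 4 and proved in Section 5.

## 2 Preliminary definitions

### 2.1 Languages and logic

Alphabets are finite and are part of the input of each decision problem. The *content* of a word is the set of its letters. For $w\in A^*$ and $q\ge1$, the vector $\pi_q(w)\in\mathbb Z_q^A$ counts each letter of $w$ modulo $q$.

**Signatures.** Every signature contains the letter predicates, equality and the order. We write $[<]$ when there is nothing else. The signature $\mathrm{Reg}$ also contains:

- the modular predicates, which test the residue of a position or of the length;
- the predicates $\min$ and $\max$;
- for every offset $j$, the predicates $y=x+j$, $a(x\pm j)$, $a(\min+j)$ and $a(\max-j)$.

**Fragments.** The formula $\exists^{r,q}x\,\varphi$ holds if the number of positions $x$ satisfying $\varphi$ is congruent to $r$ modulo $q$. The logic $\mathrm{FO{+}MOD}$ has the Boolean connectives, $\exists$, $\forall$ and all these *modular quantifiers*. The *rank* of a formula is the nesting depth of its quantifiers, of whatever kind.

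We denote by $\mathcal F_k[\sigma]$ the class of languages defined by sentences of rank at most $k$ over the signature $\sigma$. The subclass $\mathcal M_k$ of $\mathcal F_k[<]$ is obtained by allowing modular quantifiers only.

Two languages $L_1,L_2$ are *$\mathcal C$-separable* if some $K\in\mathcal C$ contains $L_1$ and is disjoint from $L_2$. A language belongs to $\mathcal C$ exactly when it is $\mathcal C$-separable from its complement.

### 2.2 Metabelian groups and flows

A group $G$ is *metabelian* if its commutator subgroup $G'$ is abelian. The basic example comes from paths in a torus.

Fix $q$. For $g\in\mathbb Z_q^A$ and $a\in A$, let $\phi_w(g,a)$ be the number of factorizations $w=w'aw''$ with $\pi_q(w')=g$. We call $\phi_w$ the *flow* of $w$, and we write $\operatorname{supp}(w)$ for the set of pairs where it is nonzero. Since
$$\phi_{uv}(g,a)=\phi_u(g,a)+\phi_v(g-\pi_q(u),a),$$
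the map $\Phi_q(w)=(\phi_w \bmod q,\ \pi_q(w))$ is a morphism into the finite metabelian group $\mathbb Z_q^{\mathbb Z_q^A\times A}\rtimes\mathbb Z_q^A$. A word $w$ is *$q$-null* if $\Phi_q(w)$ is the identity.

Every coordinate of $\Phi_q(w)$ can be tested with two nested modular quantifiers. Hence every language recognized by $\Phi_q$ belongs to $\mathcal M_2$.

## 3 Adding finitely many modular quantifiers

### 3.1 Counting congruences

We use the usual description of rank by congruences, which goes back to Thérien (1981). For natural numbers, write $m\sim_q n$ if $m\equiv n\pmod q$ and $m,n$ are both zero or both nonzero. This relation is compatible with sums.

Let $\approx$ be an equivalence on $A^*$. The *triple* of the position $w'\underline aw''$ is $([w'],a,[w''])$, where brackets denote $\approx$-classes. A *tower of modulus $q$* is a sequence $(\approx_j)_{j\ge0}$ in which $\approx_0$ is a congruence of finite index, and $u\approx_{j+1}v$ holds exactly when:

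- $u\approx_jv$, and
- for every triple for $\approx_j$, the numbers of positions of $u$ and of $v$ having this triple are $\sim_q$-equivalent.

By induction each $\approx_j$ is a congruence of finite index. Indeed, the triple of a position of $u$ in $uv$ is determined by its triple in $u$ and the class of $v$, and symmetrically.

Two towers are needed. The tower $(\equiv_j^q)$ starts from the congruence with a single class. Thus $u\equiv_1^qv$ means that $u$ and $v$ have the same content and $\pi_q(u)=\pi_q(v)$. The tower $(\cong_j^q)$ starts from the congruence that records the length modulo $q$, the first $q$ letters and the last $q$ letters. In both cases, replacing $q$ by a multiple refines the congruences.

**Lemma 1.** *A language is defined by a sentence over $[<]$ of rank at most $k$, with moduli dividing $q$, if and only if it is a union of $\equiv_k^q$-classes. Every language of $\mathcal F_k[\mathrm{Reg}]$ is a union of $\cong_k^q$-classes for some $q$.*

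*Proof.* Take a formula whose moduli divide $q$ and whose offsets are less than $q$, and let $(\approx_j)$ be the tower for its signature. The positions assigned to the free variables cut the word into factors. We claim that, at rank $j$, truth depends only on the order and letters of these positions and on the $\approx_j$-classes of the factors.

This is clear for atomic formulas. Consider a quantifier applied to a formula $\psi(y)$ of rank $j$. If $y$ falls inside a factor, the truth of $\psi$ depends only on the triple of $y$ in that factor and on the data above. So the $\approx_{j+1}$-classes determine the number of witnesses up to $\sim_q$, which proves the claim.

Conversely, suppose that the $\equiv_j^q$-classes are definable at rank $j$. Relativizing their definitions to the left and to the right of $x$ expresses the triple of $x$. One more quantifier then defines the $\equiv^q_{j+1}$-classes. ∎

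In particular, $L_1$ and $L_2$ are not $\mathcal F_k[<]$-separable if and only if, for every $q$, some $u\in L_1$ and $v\in L_2$ satisfy $u\equiv_k^qv$. For fixed $q$, the finite monoid $A^*/{\equiv_k^q}$ is computable, so definability and separation with moduli dividing $q$ are decidable.

### 3.2 A transfer theorem

**Lemma 2.** *Let $(\approx_j)$ be a tower of modulus $q$ on $C^*$, let $e\in C^*$ satisfy $e\approx_kee$, and let $h:B\to C^*$ be a map. Put*
$$\operatorname{pad}(b_1\cdots b_n)=e\,\big(e\,h(b_1)\,e\big)\cdots\big(e\,h(b_n)\,e\big)\,e .$$
*If all the words $\operatorname{pad}(u)$ are $\approx_0$-equivalent, then $u\equiv_k^qv$ implies $\operatorname{pad}(u)\approx_k\operatorname{pad}(v)$.*

*Proof.* We show by induction on $j\le k$ that $u\equiv^q_jv$ implies $\operatorname{pad}(u)\approx_j\operatorname{pad}(v)$. The case $j=0$ is the hypothesis.

Assume the statement for some $j<k$, and let $u=b_1\cdots b_n$. Consider a position in the $i$-th block, say $e\,h(b_i)\,e=w'cw''$. Since $e\approx_jee$, its triple is
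$$\big([\operatorname{pad}(b_1\cdots b_{i-1})\,w'],\ c,\ [w''\operatorname{pad}(b_{i+1}\cdots b_n)]\big).$$
By induction this depends only on $|w'|$ and on the $\equiv_j^q$-triple of position $i$ in $u$. Likewise, the triples of the positions in the two outer copies of $e$ depend only on the $\equiv_j^q$-class of $u$.

So each count in $\operatorname{pad}(u)$ is a fixed sum of counts in $u$, plus a term determined by that class. This gives the statement for $j+1$. ∎

Let $t$ and $\square$ be letters outside $B$. Define $\operatorname{act}:(B\cup\{t\})^*\to B^*$ by keeping the letters of $B$ that are preceded by an odd number of $t$'s. Define $\operatorname{er}:(B\cup\{\square\})^*\to B^*$ by erasing $\square$. Inverse images under these maps preserve regularity effectively and commute with complement.

**Theorem 3 (Transfer).** *Let $L_1,L_2\subseteq B^*$.*

1. *If they are separable in $\mathcal M_k$, then their inverse images under $\operatorname{act}$ are separable in $\mathcal M_{k+1}$, and their inverse images under $\operatorname{er}$ are separable in $\mathcal M_k$. The same holds with $\mathcal F[<]$ in place of $\mathcal M$.*
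2. *If they are not separable in $\mathcal F_k[<]$, then their inverse images under $\operatorname{act}$ are not separable in $\mathcal F_{k+1}[<]$, and their inverse images under $\operatorname{er}$ are not separable in $\mathcal F_k[\mathrm{Reg}]$.*

*Proof.* For (1), relativize all quantifiers to the positions that are kept. These are described by one modular quantifier for $\operatorname{act}$, and without quantifiers for $\operatorname{er}$.

For (2), fix an even $q$ and take $u\in L_1$, $v\in L_2$ with $u\equiv_k^qv$. Below, $N$ is a positive multiple of $q$ chosen so that $e\approx_kee$.

For $\operatorname{act}$, let $\approx_j$ be $\equiv^q_{j+1}$, and put
$$e=\Big(tt\prod_{b\in B}b\Big)^N,\qquad h(b)=t\,b\,t^{q-1}b^{q-1}.$$
Every padded word has full content and is sent to $0$ by $\pi_q$. Moreover $\operatorname{act}(\operatorname{pad}(w))=w$ for all $w$.

For $\operatorname{er}$, let $\approx_j$ be $\cong_j^q$, and put $e=\square^N$ and $h(b)=b\,\square^{q-1}$. Every padded word begins and ends with $\square^q$ and has length divisible by $q$. Moreover $\operatorname{er}(\operatorname{pad}(w))=w$.

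In both cases Lemma 2 gives $\operatorname{pad}(u)\approx_k\operatorname{pad}(v)$, and Lemma 1 concludes. ∎

## 4 Main results

By Section 3, each fixed modulus can be tested. What remains is the analogue for quantifiers of the question of Dartois and Paperman.

**The delay question.** Fix $k$. Given a regular language $L$, can one compute an integer $q$ such that, if $L\in\mathcal F_k[<]$, then $L$ has a definition of rank at most $k$ with moduli dividing $q$?

A positive answer is equivalent to the decidability of $\mathcal F_k[<]$. In one direction we test the modulus $q$. In the other, once $L$ is known to be definable, we try all moduli in turn. Table 1 summarizes the situation.

| Rank | Definability in $\mathrm{FO{+}MOD}[<]$ | Separation in $\mathrm{FO{+}MOD}[<]$ |
|---|---|---|
| $k\le1$ | decidable | decidable, from Delgado (1998) |
| $k=2$ | **decidable** | **undecidable** |
| $k\ge3$ | **undecidable** | **undecidable** |
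| unbounded | decidable, Straubing et al. (1995) | decidable, van Gool and Steinberg (2019) |

*Table 1: the bold entries are proved in this article.*

**Theorem 4 (Definability).** *Definability in $\mathcal F_k[<]$ is decidable for $k\le2$. For $k\ge3$, definability is undecidable in every class $\mathcal C$ with $\mathcal F_k[<]\subseteq\mathcal C\subseteq\mathcal F_k[\mathrm{Reg}]$. For $k=3$, this holds even if the input is given by a sentence of $\mathrm{FO}[<]$ of rank $4$.*

For separation the threshold is one rank lower, and the first-order quantifiers play no role.

**Theorem 5 (Separation).** *Separation is decidable for $\mathcal M_k$ and for $\mathcal F_k[<]$ when $k\le1$. For $k\ge2$, it is undecidable for every class $\mathcal C$ with $\mathcal M_k\subseteq\mathcal C\subseteq\mathcal F_k[\mathrm{Reg}]$.*

In particular, $\mathcal F_2[<]$ has decidable definability and undecidable separation. The next statement follows at once from Theorem 4.

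**Corollary 6.** *The delay question has a positive answer exactly for $k\le2$. No algorithm computes, from a star-free language, the least rank of an $\mathrm{FO{+}MOD}[<]$ sentence defining it.*

The proof also has an algebraic consequence. Let $\alpha:A^*\to M$ be a morphism onto a finite monoid. The *metabelian kernel* of $M$ consists of the elements $s$ such that every morphism from $A^*$ to a finite metabelian group sends some word of $\alpha^{-1}(s)$ to the identity.

**Corollary 7 (Metabelian groups).** *It is undecidable whether a regular language can be separated from $\{\varepsilon\}$ by a language recognized by a finite metabelian group. The metabelian kernel of a finite monoid is not computable.*

## 5 Solving the delay problem

We begin with the decidable cases. The other subsections build the reduction, going from machines to affine rules, then to separation, and finally to definability.

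### 5.1 Small ranks

The first lemma is the decidability of separation by abelian groups (Delgado, 1998). We recall the argument.

**Lemma 8.** *Given regular languages $X$ and $Y$, one can decide whether $\pi_q(X)\cap\pi_q(Y)\neq\emptyset$ for all $q$.*

*Proof.* By Parikh's theorem, the differences between the letter counts of a word of $X$ and a word of $Y$ form a computable finite union of sets $c+\sum_i\mathbb Np_i\subseteq\mathbb Z^A$. Modulo $q$, such a set has the same image as $c+\sum_i\mathbb Zp_i$. Taking $q=n!$, we see that the condition holds exactly when one of these cosets contains $0$ modulo every $q$. Since finitely generated abelian groups are residually finite, this means $c\in\sum_i\mathbb Zp_i$, which is decidable. ∎

This decides $\mathcal M_1$-separation. Applied to the words of each content in turn, it decides $\mathcal F_1[<]$-separation. Rank $0$ is trivial.

Rank 2 needs a lemma on graph congruences of the kind proved by Simon (see Eilenberg, 1976) and by Thérien and Weiss (1985). We include a proof of the form we use.

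**Lemma 9.** *Let $\simeq$ be a congruence on the paths of a directed graph, such that $xy\simeq yx$ and $x^{q+1}\simeq x$ for all loops $x,y$ at a common vertex. Let $u$ and $v$ be paths with the same endpoints, in which each edge occurs $\sim_q$-equivalent numbers of times. Then $u\simeq v$.*

*Proof.* Keep only the edges used by $u$. Those joining different strongly connected components are used once by each path, in the same order. Cutting $u$ and $v$ at these edges, we may assume that the graph is strongly connected. Let $w$ be any path that uses every edge, and let $o$ be its last vertex.

(a) *For every path $y$ starting at $o$, there is a path $z$ with $wyz\simeq w$.* We use induction on $y$. Suppose that $wyz\simeq w$, and let $f$ be an edge following $y$. Write $w=w_0fw_1$. Then $x=fw_1y$ is a loop, and
$$wy=w_0x\simeq w_0x^{q+1}=wy\,x^q.$$
Since $x^q=fz'$ for some path $z'$, we get $wyf\,z'z\simeq w$.

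(b) *For every loop $\ell$ at $o$, we have $w\ell^q\simeq w$.* By (a) there is a loop $z$ with $w\ell z\simeq w$. Then $w\ell^q\simeq w\ell z\ell^q\simeq w\ell^{q+1}z\simeq w$.

(c) *If a loop $\ell$ at $o$ uses each edge a multiple of $q$ times, then $w\ell\simeq w$.* For each vertex $r$, choose a path $\alpha_r$ from $o$ to $r$ and a path $\gamma_r$ back, such that $\gamma_r\alpha_r$ is the $q$-th power of a loop. Take both empty for $r=o$. By (b), applied to prefixes of $w\ell$, we may insert $\gamma_r\alpha_r$ at every visit of $\ell$ to $r$. This turns $\ell$ into a product of loops $\alpha_rf\gamma_{r'}$, one for each occurrence of an edge $f$ from $r$ to $r'$. These loops commute, so they can be grouped into $q$-th powers, which (b) deletes.

By symmetry, (c) also holds for loops placed in front of $w$. Now choose a path $z$ from the end of $u$ to its start. Then
$$u\simeq u\,(zu)^{q-1}zv=(uz)^qv\simeq v.\qquad∎$$

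Let $\eta:A^*\to M$ be the syntactic morphism of $L$, and choose $n\ge1$ such that all $n$-th powers in $M$ are idempotent. For $C\subseteq A$, let $I(C)$ be the image of the set of words containing every letter of $C$. Put
$$N_q(C)=\{\eta(x): x\in C^*,\ \pi_q(x)=0\},\qquad N(C)=\bigcap_qN_q(C).$$
The set $I(C)$ is computable, and so is $N(C)$, by Lemma 8.

**Proposition 10.** *We have $L\in\mathcal F_2[<]$ if and only if, for all $C\subseteq A$, all $x,y\in N(C)$ and all $\alpha,\beta\in I(C)$,*
$$\alpha xy\beta=\alpha yx\beta\qquad\text{and}\qquad\alpha x^{n+1}\beta=\alpha x\beta .$$

*Proof.* We consider only moduli $q$ that are multiples of $n$ and satisfy $N_q(C)=N(C)$ for all $C$. Every integer divides such a $q$, and $x^{q+1}=x^{n+1}$ holds in $M$. By Lemma 1, $L\in\mathcal F_2[<]$ exactly when $\eta$ is constant on the $\equiv^q_2$-classes for one of these $q$.

Form a graph whose vertices are the pairs of $\equiv_1^q$-classes. Each triple $(P,a,S)$ is an edge, labelled $a$, from $(P,[a]S)$ to $(P[a],S)$. The triples of a word $w$ form a path from $([\varepsilon],[w])$ to $([w],[\varepsilon])$. Two words are $\equiv_2^q$-equivalent exactly when their paths have the same endpoints and $\sim_q$-equivalent edge counts. The loops at $(P,S)$ are labelled by the words $x$ with $\pi_q(x)=0$ whose letters lie in the contents of both $P$ and $S$.

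Exchanging two consecutive loops, or raising a loop to the power $q+1$, preserves the edge counts up to $\sim_q$. So the equations are necessary.

Conversely, take two paths from $(P,S)$ to $(P',S')$, with labels $x$ and $y$. Declare them equivalent if $\eta(wxw')=\eta(wyw')$ for all $w\in P$ and $w'\in S'$. This is a congruence, and the equations say that it satisfies the hypotheses of Lemma 9. Hence $u\equiv_2^qv$ implies $\eta(u)=\eta(v)$. ∎

### 5.2 Affine rules

We use deterministic two-counter machines, started with both counters at zero. They have two halting states, *accept* and *reject*. In any other state, the machine either increments a counter, or tests a counter and decrements it if it is positive. The next state depends on the outcome of the test.

The machines that accept and the machines that reject form *recursively inseparable* sets: no decidable set contains all the former and none of the latter. This is the standard fact for Turing machines, combined with the simulation of Minsky (1967).

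A *rule* is an expression $\alpha z+\beta\to\gamma z+\delta$ with $\alpha,\beta,\gamma,\delta\in\mathbb N$. Its *instances* are the pairs of integers obtained by giving $z$ a value in $\mathbb Z$.

**Lemma 11.** *From a machine one can compute an integer $n_0\ge1$ and a finite set of rules, including $z\to z$, with the following properties.*

1. *If the machine accepts, there is a sequence $n_0,n_1,\dots,n_\ell=0$ in which every pair $(n_{j-1},n_j)$ is an instance of a rule.*
2. *If the machine rejects, there are an even $q$ and a union $U\subseteq\mathbb Z$ of residue classes modulo $q$ such that $n_0\in U$, $0\notin U$, and every instance $(n,n')$ of a rule satisfies $n\in U\iff n'\in U$.*

*Proof.* Assign the primes $2$ and $3$ to the counters, and distinct primes $r_p>5$ to the states $p$. The prime $5$ will serve as a clock. Let $n_0=r_{p_0}$, where $p_0$ is the initial state.

The rules are $z\to z$, the rule $r_{\mathrm{accept}}\,z\to0$, and the following ones, where $c$ is the prime of the counter concerned.

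- If $p$ increments and goes to $p'$, take $r_pz\to5c\,r_{p'}z$.
- If $p$ tests, and goes to $p'$ on zero and to $p''$ otherwise, take $c\,r_pz\to5r_{p''}z$, together with $r_p(cz+i)\to5r_{p'}(cz+i)$ for $0<i<c$.

Call an integer a *code* if it is nonzero and has exactly one prime factor among the $r_p$, counted with multiplicity. A code describes a configuration, given by this prime and by its valuations at $2$ and $3$. Its *time* is its valuation at $5$.

Consider an instance $(n,n')$ of a rule coming from a non-halting state $p$. Either both integers are zero, or they have equally many prime factors among the $r_p$. So $n$ is a code if and only if $n'$ is. In that case $n$ has state $p$, and $n'$ describes the next configuration at the next time. Conversely, every code with a non-halting state is the left side of such an instance. This proves (1).

Suppose that the machine rejects after $T$ steps. Let $U$ be the set of codes whose time $t$ is at most $T$ and whose configuration rejects after exactly $T-t$ steps. Then $n_0\in U$ and $0\notin U$. The previous paragraph gives the required equivalence for the rules of non-halting states. Neither side of $r_{\mathrm{accept}}\,z\to0$ ever lies in $U$.

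Finally, a run of at most $T$ steps cannot distinguish between counter values above $T$. So membership in $U$ depends only on the valuations at $2$, $3$, $5$ and the $r_p$, truncated at $T+2$. We may take $q=(30\prod_pr_p)^{T+2}$. ∎

### 5.3 Separation at rank two

Fix a machine, and number its rules $\alpha_iz+\beta_i\to\gamma_iz+\delta_i$ for $1\le i\le r$. We first work over an alphabet made of two letters $a,b$ and of *marks* $\lambda,\mu_0,\dots,\mu_r$. Define
$$X_0=\mu_0\;a^{n_0}\,(b^*\lambda\,a^*\lambda)^*\;\mu_0(\mu_0\mu_0)^*,$$
$$X_i=\mu_i\;a^{\beta_i}b^{\delta_i}\,(a^{\alpha_i}b^{\gamma_i}+\lambda)^*\,(a+b)^*\;\mu_i(\mu_i\mu_i)^*\qquad(1\le i\le r),$$
and
$$R_0=X_0X_1\cdots X_r\,(a+b)^*,\qquad J_0=\{a,b\}\cup\{\theta\theta:\theta\text{ a mark}\}.$$

Given $q$, the *place* of an occurrence of a mark is the point of $\mathbb Z_q^2$ that counts the $a$'s and the $b$'s before it. A word is *$q$-even* if every mark occurs an even number of times at every place. It is *$q$-balanced* if all these numbers are multiples of $q$.

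A word of $X_0$ draws a staircase and marks its corners with $\lambda$. A word of $X_i$ walks along the line of instances of rule $i$, where it may leave further marks. The marks $\mu_i$ will force each of these walks to return to its starting point.

**Lemma 12.**

1. *If the machine accepts, then for every even $q$ some word of $X_0X_1\cdots X_r$ is $q$-balanced.*
2. *If the machine rejects, then for some even $q$ every word of $J_0^*$ is $q$-even, and no word of $J_0^*R_0J_0^*$ is.*

*Proof.* (1) Take the sequence given by Lemma 11. Choose a word of $X_0$ whose marks $\lambda$ have the places
$$(n_0,n_1),\ (n_1,n_1),\ (n_1,n_2),\ \dots,\ (n_{\ell-1},n_\ell),\ (n_\ell,n_\ell)$$
modulo $q$. It ends at $(0,0)$, and we close it with $\mu_0^{q-1}$.

Each of these places is an instance of a rule, since $z\to z$ is one. Assign each occurrence of $\lambda$ to such a rule. In $X_i$, visit the places $(\alpha_iz+\beta_i,\gamma_iz+\delta_i)$ for $0\le z<q$. For each occurrence assigned to rule $i$, write $\lambda^{q-1}$ once at its place. Then return to $(0,0)$ and write $\mu_i^{q-1}$. The resulting word is $q$-balanced.

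(2) Take $q$ and $U$ from Lemma 11. In a word of $J_0^*$ the marks come in pairs with a common place, so the word is $q$-even. Multiplying by such words only adds pairs and translates the places. It therefore suffices to show that no word of $R_0$ is $q$-even.

Suppose that $w=w_0w_1\cdots w_rw'$ is $q$-even, with $w_i\in X_i$ and $w'\in(a+b)^*$. The mark $\mu_i$ occurs once at the start of $w_i$, an odd number of times at its end, and nowhere else. These two places must coincide. Hence every $w_i$ starts and ends at $(0,0)$.

Define $f:\mathbb Z_q^2\to\mathbb Z_2$ by $f(x,y)=\mathbf 1_U(x)+\mathbf 1_U(y)$, and sum $f$ over the places of all occurrences of $\lambda$. Since $w$ is $q$-even, the sum is $0$.

For $i\ge1$, the places in $w_i$ are instances of a rule, so $f$ vanishes on them. The places in $w_0$ have the form
$$(x_0,y_1),\ (x_1,y_1),\ (x_1,y_2),\ \dots,\ (x_{j-1},y_j),\ (x_j,y_j),$$
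with $x_0=n_0$ and $x_j=0$ in $\mathbb Z_q$. Their contribution telescopes to $\mathbf 1_U(n_0)+\mathbf 1_U(0)=1$. This is a contradiction. ∎

We now replace marks by commutators. Let $A$ consist of $a$, $b$ and two letters $s_\theta,t_\theta$ for each mark $\theta$. Let $g$ be the substitution that fixes $a$ and $b$ and sends $\theta$ to the language
$$s_\theta\,t_\theta\;s_\theta(s_\theta s_\theta)^*\;t_\theta(t_\theta t_\theta)^* .$$
Put $R=g(R_0)$ and $J=g(J_0)$. These regular languages are computable from the machine.

**Proposition 13.**

1. *If the machine rejects, then some language $K$, recognized by a morphism $\Phi_q$, contains $J^*$ and is disjoint from $J^*RJ^*$.*
2. *If the machine accepts, then every morphism from $A^*$ to a finite metabelian group sends some word of $R$ to the identity. Moreover, for every $q$ there are $q$-null words $m\in R$ and $e\in J^*$ with $\operatorname{supp}(m)=\operatorname{supp}(e)$.*

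*Proof.* (1) Take $q$ from Lemma 12. For a mark $\theta$ and a point $(x,y)\in\mathbb Z_q^2$, count the occurrences of $t_\theta$ that are preceded by an odd number of $s_\theta$'s, and by $x$ letters $a$ and $y$ letters $b$ modulo $q$. Let $K$ be the set of words for which all these counts are even. As $q$ is even, $\Phi_q$ recognizes $K$.

Each word of $g(\theta)$ contains an even number of $s_\theta$'s, and only its first $t_\theta$ follows an odd number of them. So a word of $g(w)$ belongs to $K$ exactly when $w$ is $q$-even, and Lemma 12 applies.

(2) Let $\eta:A^*\to G$ be a morphism to a finite metabelian group, and let $n$ be an even multiple of the exponent of $G$. Let $g_n$ be the morphism that fixes $a$ and $b$ and sends $\theta$ to $s_\theta t_\theta s_\theta^{n-1}t_\theta^{n-1}\in g(\theta)$. Then $\eta g_n(\theta)$ is a commutator, so it lies in $G'$.

Take an $n$-balanced word $w\in X_0\cdots X_r$, and let $\bar w$ be obtained by erasing its marks. Moving the images of $a$ and $b$ to the right gives
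$$\eta g_n(w)=\Big(\prod_{w=w'\theta w''}\eta(\overline{w'})\;\eta g_n(\theta)\;\eta(\overline{w'})^{-1}\Big)\,\eta(\bar w).$$
Since $G'$ is abelian, the factors of this product commute, and conjugation on $G'$ factors through $G/G'$. Each factor thus depends only on the mark and on its place modulo $n$. As $w$ is $n$-balanced, the product is trivial. Hence $m_0=w\,\bar w^{\,n-1}$ belongs to $R_0$ and satisfies $\eta g_n(m_0)=1$.

For the last assertion, apply this to $\eta=\Phi_q$, with $n$ a multiple of $q$. The word $m=g_n(m_0)$ is then $q$-null. Doubling every mark of $m_0$ gives a word $m_1\in J_0^*$. Because $\pi_q(g_n(\theta))=0$, the word $g_n(m_1)$ has the same support as $m$, and $\pi_q$ sends it to $0$. So $e=g_n(m_1)^q$ is $q$-null, with that same support. ∎

The condition on supports is what defeats the first-order quantifiers.

**Lemma 14.** *Let $x$ and $y$ be $q$-null words with $\operatorname{supp}(y)\subseteq\operatorname{supp}(x)$. Put $E=x^3$ and $Y=EyE$. Then*
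$$E\equiv_2^qEE\equiv_2^qY\qquad\text{and}\qquad EYE\equiv_3^qEY^{q+1}E .$$

*Proof.* Let $z$ be a product of copies of $x$ and $y$, with at least one $x$. We claim that $xzx\equiv_2^qxxx$. The two words are $\equiv_1^q$-equivalent, and the positions in the outer copies of $x$ have the same triples in both.

For a position of the middle factor, the prefix and the suffix both have the content of $x$. Its triple is therefore determined by its letter and by the value of $\pi_q$ on the prefix. The corresponding counts are given by $\phi_z$ and $\phi_x$. These flows vanish modulo $q$ and have the same support, so their values are $\sim_q$-equivalent. This proves the claim, and with it the first assertion.

Now consider the $\equiv^q_2$-triples in $EY^jE$ for $j\ge1$. Those of the two outer factors do not depend on $j$. In every copy of $Y$, the position $w'\underline cw''$ has the triple $([Ew'],c,[w''E])$. Each count thus has the form $c_0+jc_1$, and $c_0+c_1\sim_qc_0+(q+1)c_1$. ∎

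*Proof of Theorem 5.* The decidable cases follow from Lemma 8.

If the machine rejects, then $J^*$ and $J^*RJ^*$ are $\mathcal M_2$-separable by Proposition 13. If it accepts, apply Lemma 14 to $x=e$ and $y=m$. For every $q$, this gives $\equiv_2^q$-equivalent words $E\in J^*$ and $Y\in J^*RJ^*$. So the two languages are not $\mathcal F_2[<]$-separable.

For $k\ge2$, take inverse images $k-2$ times under $\operatorname{act}$, with a new letter each time, and then once under $\operatorname{er}$. By Theorem 3, the resulting languages are $\mathcal M_k$-separable if the machine rejects. They are not $\mathcal F_k[\mathrm{Reg}]$-separable if it accepts. An algorithm for $\mathcal C$-separation would therefore separate the accepting machines from the rejecting ones. ∎

*Proof of Corollary 7.* By Proposition 13, a finite metabelian group separates $R$ from $\{\varepsilon\}$ if the machine rejects, and none does if it accepts.

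Let $\alpha$ be the syntactic morphism of $R$. Its image is finite, and finite metabelian groups are closed under direct products. Hence $R$ is inseparable from $\{\varepsilon\}$ exactly when $\alpha(R)$ meets the metabelian kernel. ∎

### 5.4 Definability at rank three

The language we construct says that a word describes a product of factors from $J$ and $R$, with at most one factor from $R$. Recognizing the start of such a factor will cost two quantifiers, so that "at most one" seems to cost four. When the machine rejects, the separator $K$ saves one of them.

Take automata for $R$ and $J$ without $\varepsilon$-transitions. We may assume that each has a single initial state, with no incoming transition, and a single final state, with no outgoing transition. Merge these four states into one state $o$, and call $Q_R$ and $Q_J$ the remaining states of the two automata.

An *entry* is a transition from $o$ to $Q_R$. All words of $R$ have length at least $2$. So the loops at $o$ that do not visit $o$ in between are labelled by the words of $R$ if they begin with an entry, and by the words of $J$ otherwise.

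Order the set $Q=Q_R\cup\{o\}\cup Q_J$ so that $Q_R<o<Q_J$, and use the states as new letters. A word over $A\cup Q$ is *valid* if it has the form
$$y_0\,c_1\,y_1\cdots c_n\,y_n\qquad(n\ge0,\ c_i\in A,\ y_i\in Q^+),$$
where $\max y_0=o$ and each $(\max y_{i-1},\,c_i,\,\max y_i)$ is a transition. Let $L$ be the set of valid words in which at most one of these transitions is an entry.

**Proposition 15.** *The language $L$ is defined by a sentence of $\mathrm{FO}[<]$ of rank $4$, computable from the machine. If the machine rejects, then $L\in\mathcal F_3[<]$. If it accepts, then $L\notin\mathcal F_3[<]$.*

*Proof.* For a state $p$, the formula
$$\exists y\,\big(y<x\wedge p(y)\wedge\forall z\,(y<z<x\to z\text{ carries a letter of }Q)\big)$$
says that $p$ occurs in the block of states immediately to the left of $x$. Boolean combinations of such formulas and of their mirror images identify, at rank 2, the maxima of the two blocks around $x$. The maximum of the first block is likewise expressible at rank 2.

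We obtain a first-order sentence $\mathrm{valid}$ of rank 3 and a first-order formula $\mathrm{entry}(x)$ of rank 2. The language $L$ is defined by
$$\mathrm{valid}\ \wedge\ \forall x\,\forall x'\,\big(\mathrm{entry}(x)\wedge\mathrm{entry}(x')\to x=x'\big).$$

*The machine rejects.* Let $K\in\mathcal M_2$ be given by Proposition 13. Relativize its defining sentence to the positions before $x$ that carry a letter of $A$. This gives a formula $\kappa(x)$ of rank 2.

In a valid word, the letters of $A$ before the first entry form a word of $J^*$, so $\kappa$ holds at that entry. The letters of $A$ before a second entry form a word of $J^*RJ^*$, so $\kappa$ fails there. Thus $L$ is defined by the following sentence of rank 3:
$$\mathrm{valid}\ \wedge\ \forall x\,\big(\mathrm{entry}(x)\to\kappa(x)\big).$$

*The machine accepts.* Fix $q$, and take $m$ and $e$ from Proposition 13. Choose a loop at $o$ labelled $m$ that begins with an entry and then stays in $Q_R$ until its end. Choose a loop at $o$ labelled $e$ that avoids $Q_R$.

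Write each loop as an alternating sequence of states and letters, and replace each state $p$ by the block $\prod_{p'\le p}(p')^{q^2}$. Call the resulting words $\hat m$ and $\hat e$. Every nonempty product of these words is valid, with one entry for each copy of $\hat m$.

The $q^2$-th power of a letter is $q$-null. Inserting such powers changes neither the flow modulo $q$ nor the value of $\pi_q$ before the other letters. So $\hat m$ and $\hat e$ are $q$-null.

We check that $\operatorname{supp}(\hat m)\subseteq\operatorname{supp}(\hat e)$. For the letters of $A$, this is the equality $\operatorname{supp}(m)=\operatorname{supp}(e)$. Any other pair in $\operatorname{supp}(\hat m)$ comes from a factor $p^{q^2}$ with $p\le o$, inserted after some prefix of $m$. Some prefix of $e$ has the same value under $\pi_q$. After that prefix, the loop for $e$ is in a state at least $o$. The block inserted there also contains $p^{q^2}$, and so it contributes the same pair.

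Lemma 14, with $x=\hat e$ and $y=\hat m$, now gives $EYE\equiv_3^qEY^{q+1}E$. The first word has one entry and belongs to $L$. The second has $q+1$ entries and does not. Since $q$ was arbitrary, $L\notin\mathcal F_3[<]$. ∎

*Proof of Theorem 4.* Ranks $0$ and $1$ follow from Theorem 5, and rank $2$ from Proposition 10.

For $k\ge3$, take the inverse image of $L$ under $\operatorname{act}$ a total of $k-3$ times, and then under $\operatorname{er}$. Apply Theorem 3 to $L$ and its complement. The resulting language belongs to $\mathcal F_k[<]$ if the machine rejects, and lies outside $\mathcal F_k[\mathrm{Reg}]$ if it accepts. Recursive inseparability gives undecidability.

For $k=3$, only $\operatorname{er}$ is used, so the language is still defined in $\mathrm{FO}[<]$ at rank 4. ∎

## 6 Conclusion

We have determined, for every quantifier rank, whether definability and separation are decidable in $\mathrm{FO{+}MOD}[<]$. Both problems are decidable when the rank is unbounded, and also when the rank and the modulus are both fixed. They become undecidable when only the rank is fixed, from rank 3 and rank 2 respectively. The reason is that a large modulus can certify the outcome of a long computation, and thereby spare one quantifier.

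The argument leaves three questions untouched. It distinguishes consecutive ranks only, so it does not say how well the rank can be approximated. It needs nested modular quantifiers, so it does not apply to first-order logic of bounded rank with modular predicates alone. Finally, it depends on a bound on the nesting. It therefore does not settle separation by arbitrary finite solvable groups (Margolis, Sapir and Weil, 2001), or the related definability problem for two-variable logic with modular quantifiers (Straubing and Thérien, 2003).

## References

- D. Albert, R. Baldinger and J. Rhodes. Undecidability of the identity problem for finite semigroups. *J. Symbolic Logic* 57, 1992.
- C. J. Ash. Inevitable graphs: a proof of the type II conjecture and some related decision procedures. *Internat. J. Algebra Comput.* 1, 1991.
- K. Auinger. On the decidability of membership in the global of a monoid pseudovariety. *Internat. J. Algebra Comput.* 20, 2010.
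- K. Auinger and B. Steinberg. On the extension problem for partial permutations. *Proc. Amer. Math. Soc.* 131, 2003.
- D. A. M. Barrington, K. Compton, H. Straubing and D. Thérien. Regular languages in NC¹. *J. Comput. System Sci.* 44, 1992.
- J. R. Büchi. Weak second-order arithmetic and finite automata. *Z. Math. Logik Grundlagen Math.* 6, 1960.
- J. H. Conway. Unpredictable iterations. *Proc. Number Theory Conference*, Boulder, 1972.
- L. Dartois and C. Paperman. Adding modular predicates to first-order fragments. arXiv:1401.6576, 2014.
- M. Delgado. Abelian pointlikes of a monoid. *Semigroup Forum* 56, 1998.
- S. Eilenberg. *Automata, Languages and Machines*, vol. B. Academic Press, 1976.
- S. J. van Gool and B. Steinberg. Pointlike sets for varieties determined by groups. *Adv. Math.* 348, 2019.
- Yu. Gurevich. The word problem for certain classes of semigroups. *Algebra i Logika* 5, 1966.
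- M. Lohrey and B. Steinberg. Tilings and submonoids of metabelian groups. *Theory Comput. Syst.* 48, 2011.
- S. Margolis, M. Sapir and P. Weil. Closed subgroups in pro-V topologies and the extension problem for inverse automata. *Internat. J. Algebra Comput.* 11, 2001.
- C. Marion, P. V. Silva and G. Tracey. The pro-$k$-solvable topology on a free group. arXiv:2304.10235, 2023.
- R. McNaughton and S. Papert. *Counter-Free Automata*. MIT Press, 1971.
- M. Minsky. *Computation: Finite and Infinite Machines*. Prentice-Hall, 1967.
- T. Place, V. Ramanathan and P. Weil. Covering and separation for logical fragments with modular predicates. *Log. Methods Comput. Sci.* 15(2), 2019.
- T. Place and M. Zeitoun. Group separation strikes back. *Proc. LICS*, 2023.
- J. Rhodes and B. Steinberg. Pointlike sets, hyperdecidability and the identity problem for finite semigroups. *Internat. J. Algebra Comput.* 9, 1999.
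- M. P. Schützenberger. On finite monoids having only trivial subgroups. *Information and Control* 8, 1965.
- H. Straubing and D. Thérien. Regular languages defined by generalized first-order formulas with a bounded number of bound variables. *Theory Comput. Syst.* 36, 2003.
- H. Straubing, D. Thérien and W. Thomas. Regular languages defined with generalized quantifiers. *Inform. and Comput.* 118, 1995.
- D. Thérien. Classification of finite monoids: the language approach. *Theoret. Comput. Sci.* 14, 1981.
- D. Thérien and A. Weiss. Graph congruences and wreath products. *J. Pure Appl. Algebra* 36, 1985.
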